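\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\Ro}{\mathring{R}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cV}{\mathcal{V}}

\begin{document}
\title{Dimension-free rigidity of $SU_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

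\begin{abstract}
We prove that there is a constant $\delta_0>0$, independent of $n$, such that every Einstein metric on $SU_n$ within $C^0$ distance $\delta_0$ of the bi-invariant metric is homothetic to it. This is optimal up to the value of $\delta_0$, and the same statement for $SO_n$ is false. We deduce that the bi-Lipschitz distance from the bi-invariant metric on $SU_n$ to the other Einstein metrics has order exactly $1/n$.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
\subsection{Rigidity of Einstein metrics}
Call two metrics \emph{homothetic} if one is isometric to a constant multiple of the other. An Einstein metric on a closed manifold is \emph{rigid} if all sufficiently close Einstein metrics are homothetic to it. Koiso \cite{Koi1} found that the bi-invariant metric $g_0$ on $SU_n$, $n\geq3$, has a space of infinitesimal Einstein deformations isomorphic to $\mathfrak{su}_n\oplus\mathfrak{su}_n$. Batat, Hall, Murphy and Waldron \cite{BHMW} proved that $g_0$ is nevertheless rigid when $n$ is odd.

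A theorem of this kind does not say how close is sufficiently close. The neighbourhood comes from the implicit function theorem, is defined by a norm involving derivatives, and depends on $n$ in an unknown way. Our main result is that a $C^0$ ball of one fixed radius works for every $n$, odd or even.

\begin{theorem}\label{ThmA}
There is an absolute constant $\delta_0>0$ with the following property. Let $n\geq 2$ and let $g_0$ be a bi-invariant metric on $SU_n$. If $g$ is an Einstein metric on $SU_n$ and
\[
|g-g_0|_{g_0}\leq\delta_0\quad\text{at every point,}
\]
then $g$ is homothetic to $g_0$.
\end{theorem}

The norm is the usual tensor norm: if $g$ has eigenvalues $1+\lambda_i$ with respect to $g_0$, then $|g-g_0|^2_{g_0}=\sum\lambda_i^2$. Nothing is assumed about the symmetries, gauge, derivatives or Einstein constant of $g$.

The proof has three parts. First, the Ricci--DeTurck operator satisfies estimates that do not involve the dimension (Section \ref{sec:deform}). Secondly, we solve the Ricci--DeTurck equation to third order, modulo an obstruction, with bounds uniform in $n$. We show that the obstruction dominates the remainder on a ball of fixed radius (Section \ref{sec:calcs}). Thirdly, a given Einstein metric must be brought into a good gauge without leaving that ball. The implicit function theorem does not do this uniformly, as the Jacobi operator of the identity map has an eigenvalue of size $2/n^2$. We iterate a modified Ricci--DeTurck flow instead, and use an isometry invariant of the curvature to keep the iterates in the ball (Section \ref{sec:flow}).

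\subsection{The distance to other Einstein metrics}
Let $\mathcal E_n$ be the set of Einstein metrics on $SU_n$ that are not homothetic to $g_0$, and put
\[
r_n=\inf_{g\in\mathcal E_n}\ \sup_{SU_n}|g-g_0|_{g_0},\qquad
b_n=\inf\{b>0:\ g_0\leq g\leq(1+b)g_0\text{ for some }g\in\mathcal E_n\}.
\]
Theorem \ref{ThmA} gives the correct order of both quantities.

\begin{theorem}\label{ThmB}
Let $j=1$ for odd $n$ and $j=2$ for even $n$. As $n\to\infty$,
\[
\delta_0\leq r_n\leq \frac{j}{\sqrt2}+o(1),\qquad \frac{\delta_0}{n}\leq b_n\leq\frac{2j+o(1)}{n}.
\]
For $SO_n$, the quantity analogous to $r_n$ is $O(n^{-1/2})$.
\end{theorem}

For large $n$ the group $SO_n$ has no infinitesimal Einstein deformations and is therefore rigid \cite{Koi1}. So the uniformity in Theorem \ref{ThmA} is not a consequence of the rigidity of each group in the series. We do not determine the best value of $\delta_0$.

\subsection{Existing work on rigidity}
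The second order obstruction is due to Koiso \cite{Koi2}, and the description of the infinitesimal deformations of $SU_n$ to Gasqui and Goldschmidt \cite{GG}. After \cite{BHMW}, the obstruction was computed for complex Grassmannians by Nagy and Semmelmann \cite{NS}, Hall \cite{Hall}, and Schwahn and Semmelmann \cite{SS1}, and for $SU_n/SO_n$ and $SU_{2n}/Sp_n$ by Hall, Schwahn and Semmelmann \cite{HSS}; see the survey \cite{SS2}. Nagy \cite{Nagy} has studied the third order equation for K\"ahler--Einstein metrics. The rigidity results in these works are qualitative.

Derdzinski and Gal \cite{DG} proved that, for each $n$, the metric $g_0$ is isolated among normalised left-invariant Einstein metrics. They reduce to a matrix satisfying a quadratic equation and then use a rationality property of its eigenvalues. The integrality step in Proposition \ref{prop:loj} is a quantitative relative of that idea. The upper bounds in Theorem \ref{ThmB} come from known metrics of D'Atri and Ziller \cite{DZ} and Jensen \cite{Jen}.

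Smoothing metrics that are $C^0$ close to a background by DeTurck's flow \cite{DeT} goes back to Shi \cite{Shi} and Simon \cite{Sim}, with constants depending on the dimension. The counting of powers of $n$ in Section \ref{sec:approx} is a tensorial version of the trace polynomial calculus on unitary groups \cite{Ceb,DHK}.

\subsection{Conventions}
Einstein $3$-manifolds have constant curvature, so we assume $n\geq3$. We write $G=SU_n$ and $N=n^2-1$, and scale $g_0$ so that $\Ric(g_0)=g_0$. Connections, traces and norms are those of $g_0$ unless stated otherwise, and $\Delta=\tr\nabla^2$. Indices refer to an orthonormal frame $\{e_i\}$ and are summed when repeated. We multiply $2$-tensors as matrices and identify vectors with $1$-forms.

For a tensor $\xi$ put $|\xi|_r=\sum_{j\leq r}|\nabla^j\xi|$. The supremum and $L^2$ norm of this function are $\|\xi\|_{C^r}$ and $\|\xi\|_{H^r}$. Integrals, the $L^2$ product $(\cdot,\cdot)$ and the $L^2$ norm $\|\cdot\|$ use the Haar probability measure.

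\emph{The letter $C$, the symbol $O(\cdot)$ and the word ``small'' refer to constants independent of $n$.} A constant $C_T$ may depend on a time $T$ but on nothing else. All tensor ranks and orders of differentiation that occur are bounded.

\section{Deformations of Einstein metrics}\label{sec:deform}
\subsection{Tensors on $SU_n$}
By left translation and division by $\sqrt{-1}$, we regard tangent vectors as trace-free Hermitian matrices. Then $g_0(X,Y)=\frac n2\tr(XY)$. Set
\[
\nu=1-\frac4{n^2},\qquad \mu=\frac12-\frac6{n^2}=\frac{3\nu}2-1 .
\]
Let $h_XY$ be the trace-free part of $\frac12(XY+YX)$. By diagonalising $X$ one finds
\begin{equation}\label{eq:hX}
\tr h_X=0,\qquad \tr h_X^2=\nu|X|^2,\qquad \tr h_X^3=\mu\,h_X(X,X).
\end{equation}
The $3$-tensors
\[
f(X,Y,Z)=\big\langle\tfrac{\sqrt{-1}}2[X,Y],Z\big\rangle,\qquad d(X,Y,Z)=\nu^{-1/2}\langle h_XY,Z\rangle
\]
are parallel; $f$ is alternating and $d$ is symmetric. Write $(J_X)_{ij}=f_{ijk}X_k$ and $(D_X)_{ij}=d_{ijk}X_k$, and abbreviate $J_a=J_{e_a}$, $D_a=D_{e_a}$. The maps $X\mapsto J_X$ and $X\mapsto D_X$ are isometric, and $J_aJ_a^{\top}=D_aD_a=1$.

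The curvature tensor is $R_{ijkl}=f_{ijm}f_{klm}$. Let the $J_a$ act on tensors as derivations and put $q=-\sum_aJ_a^2$. This is the Casimir operator of the isotropy group, normalised to be $1$ on vectors, and $0\leq q\leq C$. The Ricci identity reads
\begin{equation}\label{eq:ricci}
[\nabla_i,\nabla_j]\xi=f_{ija}\,J_a\cdot\xi,\qquad\text{so}\qquad\sum_{i,j}|[\nabla_i,\nabla_j]\xi|^2=\langle q\xi,\xi\rangle .
\end{equation}
On $2$-tensors, the operator $\Ro M=J_aMJ_a^\top$ equals $1-q/2$ and has norm at most $1$. From $\Ro J_X=\frac12J_X$, $\Ro D_X=\frac12D_X$ and $[J_a,D_b]=-f_{abc}D_c$ we get the classical identities (cf.\ \cite{MSW})
\begin{equation}\label{eq:tri}
\tr(J_aJ_bD_c)=-\tfrac12d_{abc},\qquad \tr(J_aD_bD_c)=-\tfrac12f_{abc}.
\end{equation}

On every tensor bundle define
\[
L=\Delta+2-q .
\]
On symmetric $2$-tensors this is $\Delta+2\Ro$. The Lichnerowicz Laplacian $q-\Delta$ of a symmetric space is the Casimir operator of its group of motions, here $G\times G$ (see \cite{Koi1}). Hence $L$ commutes with $\nabla$ and with all parallel bundle maps. In particular $\|\xi\|_{H^r}$ and $\|(3-L)^{r/2}\xi\|$ are equivalent, uniformly in $n$.

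If $\partial_t\xi=L\xi$, then $(\partial_t-\Delta)|\nabla^j\xi|^2\leq-2|\nabla^{j+1}\xi|^2+4|\nabla^j\xi|^2$. The maximum principle, applied to $|\nabla^j\xi|^2$ and to $\sum_{j\leq r}t^j|\nabla^j\xi|^2/j!$, gives for $0\leq t\leq T$
\begin{equation}\label{eq:heat}
\|e^{tL}\xi\|_{C^r}\leq C_T\|\xi\|_{C^r},\qquad t^{r/2}\|e^{tL}\xi\|_{C^r}\leq C_T\|\xi\|_{C^0}.
\end{equation}

\subsection{The Ricci--DeTurck operator}
Let $g=g_0+h$ and $\gamma=g^{-1}$, and let $\Gamma$ be the difference of the Levi-Civita connections. Define
\[
w(g)_l=\gamma^{ij}\big(\nabla_ih_{jl}-\tfrac12\nabla_lh_{ij}\big),\qquad P(g)=-2\Ric(g)+2g+\Lie_{\gamma w(g)}\,g .
\]
By \cite[Lemma 2.1]{Shi},
\begin{equation}\label{eq:P}
P(g)=\gamma^{ab}\nabla_a\nabla_bh-g\,\Ro(\gamma-1)-\Ro(\gamma-1)\,g+Q,
\end{equation}
where
\begin{multline*}
Q_{ij}=\tfrac12\gamma^{ab}\gamma^{cd}\big(\nabla_ih_{ca}\nabla_jh_{db}+2\nabla_ah_{jc}\nabla_dh_{ib}-2\nabla_ah_{jc}\nabla_bh_{id}\\
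-2\nabla_jh_{ca}\nabla_bh_{id}-2\nabla_ih_{ca}\nabla_bh_{jd}\big).
\end{multline*}
The linearisations of $P$ and $w$ at $g_0$ are $L$ and $\beta=\dv-\frac12\nabla\tr$. We also have $\beta(\Lie_Xg_0)=LX$.

Taking a trace can increase a norm by a factor $\sqrt N$. By contrast, contracting indices of one tensor with indices of \emph{another} gives a tensor whose norm is at most the product of the two norms. If $|h|\leq\frac12$, then $|\gamma-1|\leq2|h|$, and applying $g$ or $\gamma$ to an index at most doubles a norm. The nonlinear parts of $P$ and $w$ involve only these operations and $\Ro$. Hence
\begin{equation}\label{eq:quad}
|P(g)-Lh|_j\leq C|h|_{j+2}^2\qquad\text{if }|h|_{j+2}\leq\tfrac12 .
\end{equation}
For the same reason, if $\|g-g_0\|_{C^2}$ and $\|g'-g_0\|_{C^3}$ are at most $\delta\leq\frac12$ and $k=g-g'$, then
\begin{equation}\label{eq:diff}
|P(g)-P(g')-Lk|_j\leq C\delta|k|_{j+2}\ \ (j=0,1),\qquad |w(g)-w(g')-\beta k|\leq C\delta|k|_1 .
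\end{equation}

Given a time-dependent vector field $X$, consider the flow
\begin{equation}\label{eq:flow}
\partial_tg=P(g)+\Lie_Xg .
\end{equation}
It differs by diffeomorphisms from the flow $\partial_tg=-2\Ric(g)+2g$, whose solutions are unique. Thus if $\Ric(g(0))=\lambda g(0)$, then
\begin{equation}\label{eq:isom}
g(t)\text{ is isometric to }\big(\lambda+(1-\lambda)e^{2t}\big)g(0).
\end{equation}

\begin{lemma}\label{lem:smooth}
Fix $T$ and let $\delta$ be small in terms of $T$. Suppose that $g(0)$ is smooth, $\|h(0)\|_{C^0}\leq\delta$ and $\|X(t)\|_{C^7}\leq\delta$. Then \eqref{eq:flow} has a solution on $[0,T]$, and $t^{j/2}|\nabla^jh|\leq C_T\delta$ for $j\leq6$. If also $\|h(0)\|_{C^2}\leq\delta$, then $\|h(t)\|_{C^2}\leq C_T\delta$ on $[0,T]$.
\end{lemma}

\begin{proof}
The equation is strictly parabolic, so it suffices to prove the bounds for as long as the solution exists. Let $\square=\partial_t-\gamma^{ab}\nabla_a\nabla_b$. To commute $\nabla^j$ with $\Delta$ we use $[\nabla^j,\Delta]=[\nabla^j,q]$, and for the term $(\gamma-1)^{ab}\nabla_a\nabla_b$ we use \eqref{eq:ricci}. While $|h|\leq\frac12$, this gives
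\[
|\square\nabla^jh|\leq C\Big(\delta+|h|_j+\delta|h|_{j+1}+\sum\prod_i|\nabla^{l_i}h|\Big).
\]
Here the sum is finite, and each product has at least two factors, with $l_i\leq j+1$ and $\sum l_i\leq j+2$. Put
\[
a_l=t^{l/2}|\nabla^lh|,\qquad u=\sum_{j\leq6}12^{-j}a_j^2,\qquad v=t^{-1}\sum_{j\leq6}12^{-j}a_{j+1}^2 .
\]
Since $\gamma\geq\frac23$, the gradient terms contribute at most $-\frac43v$ to $\square u$. Differentiating the weights $t^j$ contributes at most $\frac12v$.

Suppose $u\leq\frac14$. A product with $\sum l_i=j+2$ has two factors of positive order, and so contributes at most $C\sqrt u\,v$. All other terms contribute at most $C_T(\delta^2+u+\sqrt{uv})$. Therefore
\[
\square u\leq-\big(\tfrac12-C\sqrt u\big)v+C_T(\delta^2+u).
\]
As $u\leq\delta^2$ initially, the maximum principle gives $u\leq C_T\delta^2$. The last assertion follows in the same way, summing over $j\leq2$ and omitting the powers of $t$.
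\end{proof}

\section{Input from Representation Theory}\label{sec:rep}
Let $\eta=(A,B)$ be a pair of trace-free Hermitian matrices. We use the same letters for the left-invariant extension of $A$ and the right-invariant extension of $B$. At $U\in G$ these fields have the values $A$ and $U^{-1}BU$, and
\begin{equation}\label{eq:nablaAB}
\nabla_XA=\tfrac{\sqrt{-1}}2[X,A]=-J_XA,\qquad\nabla_XB=-\tfrac{\sqrt{-1}}2[X,B]=J_XB .
\end{equation}
The infinitesimal Einstein deformations of $g_0$ are the tensors $h_\eta=h_{A+B}$ \cite{GG,BHMW}. They are trace-free and divergence-free, and $\Delta h_\eta=-h_\eta$. Moreover $\|h_\eta\|^2=\nu|\eta|^2$, where $|\eta|^2=|A|^2+|B|^2$. We denote the space of these tensors by $\varepsilon$, and the $L^2$ projection onto it by $\Pi$.

Let $\cF$ be the space of functions $U\mapsto\operatorname{Re}\tr(MU)$, where $M$ is a complex matrix. For $u\in\cF$ we have $\Delta u=-(2-2/n^2)u$. If $\Hess_0$ denotes the trace-free Hessian, it follows that
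\begin{equation}\label{eq:F}
\begin{gathered}
\beta(ug_0)=(1-\tfrac N2)\nabla u,\qquad\beta(\Hess u)=n^{-2}\nabla u,\\
\dv\Hess_0u=-\nu\nabla u,\qquad\|\Hess_0u\|^2=\nu\|\nabla u\|^2 .
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:spec}
On symmetric $2$-tensors and on vector fields, the only eigenspaces of $L$ with eigenvalue greater than $-\frac12$ are the following:
\[
\begin{array}{c|c|c}
\text{eigenvalue}&\text{symmetric $2$-tensors}&\text{vector fields}\\\hline
2&\mathbb Rg_0&0\\
2/n^2&\{ug_0+\Hess v:\ u,v\in\cF\}&\nabla\cF\\
0&\varepsilon&\text{Killing fields}
\end{array}
\]
On tensor fields of $G\times G$-type $\mathfrak g\otimes\mathfrak g$ we have $L=-2$.
\end{lemma}

\begin{proof}
Let $c_\lambda$ be the Casimir constant of the representation $V_\lambda$ of $G$, normalised to be $1$ on the adjoint representation $\mathfrak g$. By Frobenius reciprocity, $V_\lambda\otimes V_{\lambda'}^*$ occurs in the sections of the bundle with fibre $E$ with multiplicity $\dim\operatorname{Hom}_G(V_\lambda\otimes V_{\lambda'}^*,E_{\mathbb C})$. On this component $L=2-2(c_\lambda+c_{\lambda'})$. It can occur only if $V_\lambda$ and $V_{\lambda'}$ have the same central character.

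The function $c_\lambda$ is superadditive on dominant weights. On the fundamental weight $\omega_k$ it equals $k(n-k)(n+1)/(2n^2)$. This is at least $\frac49$, and at least $\frac58$ if $2\leq k\leq n-2$. So if $c_\lambda+c_{\lambda'}<\frac54$, then $\lambda+\lambda'$ is a sum of at most two fundamental weights. Comparing central characters leaves only
\[
(0,0),\quad(\omega_1,\omega_1),\quad(\omega_{n-1},\omega_{n-1}),\quad(\omega_1+\omega_{n-1},0),\quad(0,\omega_1+\omega_{n-1}).
\]
The trivial and adjoint representations each occur once in $s^2(\mathfrak g)$. Hence the spaces in the table exhaust these components.
\end{proof}

\begin{lemma}\label{lem:korn}
If $X$ is orthogonal to the Killing fields, then $\|X\|\leq\|\Lie_Xg_0\|$.
\end{lemma}

\begin{proof}
Integration by parts gives $\frac12\|\Lie_Xg_0\|^2=-(LX,X)+\|\dv X\|^2$. We may treat each isotypic component separately. On $\nabla\cF$ the right side is $(2-4/n^2)\|X\|^2$, and on the remaining components it is at least $\frac12\|X\|^2$.
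\end{proof}

Let $\cV$ be the bundle of $2$-tensors orthogonal to $g_0$ and to all $J_X$ and $D_X$. On this bundle the heat flow decays uniformly in $n$, even in the supremum norm.

\begin{lemma}\label{lem:decay}
If $n\geq64$, $T\geq2$ and $\xi$ is a section of $\cV$, then $\|e^{TL}\xi\|_{C^4}\leq Ce^{-T/32}\|\xi\|_{C^0}$.
\end{lemma}

\begin{proof}
The complexified fibre of $\cV$ has highest weights $2\omega_1+2\omega_{n-1}$, $2\omega_1+\omega_{n-2}$, $\omega_2+2\omega_{n-1}$ and $\omega_2+\omega_{n-2}$. The corresponding values of $q$ are $2+\frac2n$, $2$, $2$ and $2-\frac2n$. In particular \eqref{eq:ricci} gives $|\xi|^2\leq4|\nabla^2\xi|^2$. Along $\partial_t\xi=L\xi$, the function $u=|\xi|^2+\frac14|\nabla\xi|^2$ therefore satisfies
\[
(\partial_t-\Delta)u\leq\tfrac4n|\xi|^2-|\nabla\xi|^2-\tfrac12|\nabla^2\xi|^2\leq-\tfrac1{16}u .
\]
Use the maximum principle on $[1,T-1]$, and \eqref{eq:heat} on $[0,1]$ and $[T-1,T]$.
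\end{proof}

\section{Calculations for $SU_n$}\label{sec:calcs}
Write $\tau=\frac1n\tr$ for the normalised trace of $n\times n$ matrices, and $M_0=M-\tau(M)$. Besides $|\eta|$ we use the smaller norm
\[
\rho=\rho(\eta)=\max(\|A\|_\op,\|B\|_\op)\leq|\eta|.
\]

\subsection{Approximate solutions}\label{sec:approx}
\begin{definition}
Consider tensor fields $\xi$ of a fixed rank $r$, defined for all $n$ and $\eta$. We call $\xi$ \emph{admissible of degree $p$} if
\[
\xi(X_1,\dots,X_r)=n^2\sum_\alpha c_\alpha(n)\prod_i\tau(W_{\alpha i}),
\]
where the $c_\alpha(n)$ are bounded complex numbers and the $W_{\alpha i}$ form a fixed finite list of words in the values of $A,B,X_1,\dots,X_r$. Each product must contain each $X_j$ once, and $p$ letters from $\{A,B\}$.
\end{definition}

For example, $g_0$ and $R$ are admissible of degree $0$, and $h_\eta$ is admissible of degree $1$.

\begin{lemma}\label{lem:adm}
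Admissibility is preserved by
\begin{enumerate}[\upshape(i)]
\item covariant differentiation, traces, and contraction of one tensor with another over at least one pair of indices;
\item the operators $\Pi$ and $L^{-1}(1-\Pi)$ on symmetric $2$-tensors.
\end{enumerate}
If $\xi$ is admissible, with rank at least $1$ and degree $p\geq1$, then $|\xi|\leq C|\eta|\rho^{p-1}$.
\end{lemma}

\begin{proof}
Part (i) follows from \eqref{eq:nablaAB} and the completeness relations
\begin{align*}
\tau(We_iW'e_i)&=2\tau(W)\tau(W')-2n^{-2}\tau(WW'),\\
\tau(We_i)\,\tau(W'e_i)&=2n^{-2}\big(\tau(WW')-\tau(W)\tau(W')\big).
\end{align*}
When two tensors are contracted, the second relation removes one of the two factors $n^2$.

For (ii), note that $\eta\mapsto\xi$ is an equivariant polynomial map. Its values span a quotient of the $G\times G$-module $(\mathfrak g\oplus\mathfrak g)^{\otimes p}$. By Schur--Weyl duality, this module has a bounded number of irreducible summands. The centre acts trivially on it, so the eigenvalue $2/n^2$ does not occur. By Lemma \ref{lem:spec}, $L$ has boundedly many non-zero eigenvalues $\ell$ on the span, and they satisfy $|\ell|\geq\frac12$. Put $m(z)=\prod_\ell(1-z/\ell)$. On the span, $\Pi$ and $L^{-1}(1-\Pi)$ are obtained by substituting $L$ into $m(z)$ and $(1-m(z))/z$. These polynomials have bounded degrees and coefficients, and $L$ preserves admissibility by (i).

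Finally, the function $|\xi|^2$ is admissible of degree $2p$. As $\tau(A)=\tau(B)=0$, each non-zero product in it contains a word of length at least two. By H\"older's inequality, the product has modulus at most $(\tau(A^2)+\tau(B^2))\rho^{2p-2}=2n^{-2}|\eta|^2\rho^{2p-2}$.
\end{proof}

We now set $h^{(1)}=h_\eta$ and define
\[
g_\eta=g_0+h^{(1)}+h^{(2)}+h^{(3)},
\]
where $h^{(2)},h^{(3)}\perp\varepsilon$ are homogeneous of degrees $2$ and $3$ in $\eta$ and are chosen as follows. The part of $P(g_\eta)$ of degree $p$ has the form $Lh^{(p)}+\Sigma_p$, with $\Sigma_p$ determined by the terms of lower degree. For $p=2,3$ put
\[
h^{(p)}=-L^{-1}(1-\Pi)\Sigma_p,\qquad h_{\Phi^{(p)}(\eta)}=\Pi\Sigma_p .
\]
We call $\Phi=\Phi^{(2)}+\Phi^{(3)}$ the \emph{obstruction map}. Its value is a pair of matrices $(\Phi_1,\Phi_2)$. The construction is equivariant under all isometries of $g_0$. These include inversion, which exchanges $A$ and $B$.

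\begin{lemma}\label{lem:approx}
For small $|\eta|$,
\[
|h^{(p)}|_3\leq C|\eta|\rho^{p-1},\qquad|\Phi^{(p)}(\eta)|\leq C|\eta|\rho^{p-1},\qquad|P(g_\eta)-h_{\Phi(\eta)}|_1\leq C|\eta|\rho^3 .
\]
Moreover $w(g_\eta)$ is orthogonal to $\nabla\cF$ and to the Killing fields.
\end{lemma}

\begin{proof}
By \eqref{eq:P} and Lemma \ref{lem:adm}, the tensors $\Sigma_p$, $h^{(p)}$ and $\Pi\Sigma_p$ are admissible of degree $p$. This gives the first two bounds.

Let $h=g_\eta-g_0$, so that $\gamma=1-h+h^2-h^3+h^4\gamma$ and $|h^4\gamma|_1\leq C|\eta|\rho^3$. Omitting the term $h^4\gamma$ changes \eqref{eq:P} by at most $C|\eta|\rho^3$ in $|\cdot|_1$. What remains is $h_{\Phi(\eta)}$ plus finitely many admissible tensors of degree at least $4$. This gives the third bound.

The field $w(g_\eta)$ is invariant under the centre of $G$, and so is orthogonal to $\nabla\cF$. For the last claim we may take $A$ and $B$ diagonal. Then $h_\eta$, and hence $w(g_\eta)$, is invariant under complex conjugation and under left and right translation by diagonal matrices. No non-zero Killing field has all of these symmetries.
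\end{proof}

The matrix $\Phi_1$ is equivariant under conjugation of $A$ and invariant under conjugation of $B$. By classical invariant theory,
\begin{equation}\label{eq:Phi}
\Phi_1(\eta)=c_0(A^2)_0+c_1(A^3)_0+\big(c_2\tau(A^2)+c_3\tau(B^2)\big)A,
\end{equation}
where for $n=3$ the Cayley--Hamilton theorem lets us take $c_1=0$.

The coefficients $c_1,c_2,c_3$ are bounded independently of $n$. To see this, let $A$ have the eigenvalues $1$ and $-1$ with multiplicity $l$ each, and $0$ otherwise. With $B=0$, Lemma \ref{lem:approx} gives $|c_1+2lc_2/n|\leq C$. Taking $l=1$ and $l=\lfloor n/2\rfloor$ bounds $c_1$ and $c_2$. Taking $B=A$ and $l=\lfloor n/2\rfloor$ then bounds $c_3$.

\subsection{Computing $\Phi$}
\begin{proposition}\label{prop:coeff}
For all $n\geq3$ we have $c_0=1/\nu$. For even $n$,
\[
c_1+c_2=\frac2\nu,\qquad c_3=-\frac{n^2}{2N}.
\]
\end{proposition}

The value of $c_0$ is equivalent to the computation of Koiso's obstruction in \cite{BHMW}. The proof of the proposition occupies the rest of this subsection.

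Put $h=h_\eta$, $Z=A+B$ and $Y=A-B$, and introduce the symmetric tensors
\[
(M_1)_{ij}=\langle\nabla_ih,\nabla_jh\rangle,\qquad M_2=\nabla_ah\,\nabla_ah,\qquad M_3=-h_{ab}\nabla_a\nabla_bh .
\]
By \eqref{eq:nablaAB} we have $\nabla_ah=-h_{J_aY}=-[J_a,h_Y]$ and $\nabla_a\nabla_bZ=J_bJ_aZ$. The Leibniz rule gives $q(h_Y^2)=2h_Y^2-2M_2$. Hence
\begin{equation}\label{eq:M}
M_1=-\nu J_Y^2,\qquad M_2=\Ro(h_Y^2),\qquad M_3=\tfrac12h_{(Z^2)_0}.
\end{equation}
Since $\tr([X,Y]X^2)=0$, we also have
\begin{equation}\label{eq:killing}
\nabla_ih_{jk}+\nabla_jh_{ki}+\nabla_kh_{ij}=0 .
\end{equation}
This identity reduces the quadratic part of $Q$ to $2M_1-2M_2$.

Write $g_{s\eta}=\exp(sh+s^2k+O(s^3))$. Using $\Delta(h^2)=2M_2-2h^2$ and $\Ro h=\frac12h$, the coefficient of $s^2$ in \eqref{eq:P} gives
\begin{equation}\label{eq:second}
Lk+\Sigma=h_{\Phi^{(2)}(\eta)},\qquad\Sigma=2M_1-M_2+M_3-\Ro(h^2).
\end{equation}
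If $B=0$, then \eqref{eq:hX}, \eqref{eq:tri} and \eqref{eq:M} show that
\[
\langle\Sigma,h\rangle=\big(\nu-\tfrac\mu2+\tfrac\nu2-\tfrac\mu2\big)h_A(A,A)=h_A(A,A).
\]
On the other hand $(\Sigma,h)=\nu c_0h_A(A,A)$ by \eqref{eq:second}. Thus $c_0=1/\nu$.

From now on let $n=2m$, $\Lambda=\operatorname{Diag}(1_m,-1_m)$ and $\eta=(x\Lambda,y\Lambda)$. Then $\Phi^{(2)}(\eta)=0$. We shall read off $\Phi^{(3)}(\eta)$ from the functional
\[
\cS(g)=\frac1{\operatorname{Vol}(g_0)}\int_G\big(\operatorname{scal}_g-(N-2)\big)\,d\mathrm{Vol}_g .
\]
Up to the normalising factor, its gradient is $-E+\frac12(\tr_gE)g$, where $E=\Ric(g)-g$. Let $\cS_p(v)$ be the part of $\cS(\exp v)$ of degree $p$ in $v$. The linearisation of $E$ is $\frac12(\Lie_{\beta v}g_0-Lv)$, so
\begin{equation}\label{eq:S2}
\cS_2(v)=\tfrac14\big(Lv,\,v-\tfrac12(\tr v)g_0\big)+\tfrac12\|\beta v\|^2 .
\end{equation}
The null space of this form contains $\varepsilon$ and all Lie derivatives of $g_0$.

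\begin{lemma}\label{lem:action}
We have $\beta k=\frac12\dv(h^2)$ and
\[
\frac{\nu n^2}{16}\Big((c_1+c_2)(x^4+y^4)+2c_3x^2y^2\Big)=\cS_4(h)-\cS_2(k).
\]
\end{lemma}

\begin{proof}
Expanding gives $w(g_{s\eta})=s^2w_2+s^3w_3+O(s^4)$ with $w_2=\beta k-\frac12\dv(h^2)$. Since $P(g_{s\eta})=O(s^3)$, we have $E=\frac12s^2\Lie_{w_2}g_0+O(s^3)$. The contracted Bianchi identity now gives $Lw_2=0$. So $w_2$ is a Killing field, and it vanishes by Lemma \ref{lem:approx}. It follows that
\[
E=\tfrac12s^3\big(\Lie_{w_3}g_0-h_{\Phi^{(3)}(\eta)}\big)+O(s^4).
\]
As $h$ is trace-free and divergence-free, $\frac d{ds}\cS(g_{s\eta})=\frac12s^3(h_{\Phi^{(3)}(\eta)},h)+O(s^4)$. Since $|\Lambda|^2=n^2/2$, the left side of the stated identity is therefore the coefficient of $s^4$ in $\cS(g_{s\eta})$.

That coefficient also equals $\cS_4(h)+d\cS_3|_h(k)+\cS_2(k)$. The gradient of $\cS$ is $O(s^3)$ along the curve, so $d\cS_3|_h+d\cS_2|_k=0$. Evaluating on $k$ gives $d\cS_3|_h(k)=-2\cS_2(k)$.
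\end{proof}

To describe the terms that are bilinear in $A$ and $B$, put
\[
\varphi=\langle A,B\rangle,\qquad V=h_AB,\qquad H=\tfrac12(h_Ah_B+h_Bh_A),\qquad\omega=\frac{|A|^2|B|^2}N=\frac{n^4x^2y^2}{4N}.
\]
These fields have type $\mathfrak g\otimes\mathfrak g$, so $L=-2$ on them and $\Delta\varphi=-4\varphi$. By \eqref{eq:nablaAB}, $\Hess\varphi(X,X)=4\langle\nabla_XA,\nabla_XB\rangle$. Hence the bilinear parts of $h^2$, $M_1$, $M_2$, $M_3$ are, respectively,
\begin{equation}\label{eq:mixed}
2H,\qquad\tfrac\nu2\Hess\varphi,\qquad-2\Ro H,\qquad h_V .
\end{equation}
By \eqref{eq:killing},
\begin{equation}\label{eq:divH}
\dv(h^2)=-\tfrac14\nabla|h|^2=-\tfrac\nu2\nabla\varphi,\qquad\text{so}\qquad\beta k=\dv H=-\tfrac\nu4\nabla\varphi .
\end{equation}
If an isotropy invariant expression $I(A,B)$ is quadratic in each argument, Schur's lemma gives
\begin{equation}\label{eq:schur}
\int_GI(A,B)=\frac\omega N\sum_{a,b}I(e_a,e_b).
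\end{equation}
In particular $\|\varphi\|^2=\omega$, $\|\nabla\varphi\|^2=4\omega$ and $\|V\|^2=\nu\omega$.

\begin{lemma}\label{lem:S2}
$\cS_2(k)=-\frac{n^2}8(x^4+y^4)$.
\end{lemma}

\begin{proof}
Modulo $\varepsilon$, the solution of $Lk=-\Sigma$ is $k_A+k_B+k_{AB}$, where the three terms are proportional to $x^2$, $y^2$ and $xy$.

Let $p_0$, $p_1$, $p_2$ be the left-invariant projections onto $\mathbb R\Lambda$, onto $\mathfrak{su}_m\oplus\mathfrak{su}_m$, and onto the off-diagonal blocks. Their ranks are $1$, $\nu n^2/2$ and $n^2/2$. We have
\[
h_A^2=x^2p_1,\qquad-J_A^2=x^2p_2,\qquad\Ro p_0=\tfrac12(1-\nu)p_2,\qquad\Ro p_1=\tfrac12(p_1+\nu p_2).
\]
In the last formula, the coefficient of $p_1$ is the ratio of the Killing forms of $\mathfrak{su}_m$ and $\mathfrak{su}_n$. The coefficients of $p_2$ follow because $\Ro$ preserves traces. The $x^2$ term of $\Sigma$ is thus $x^2(\nu p_2-p_1)$. On left-invariant tensors $\Delta=-q$, so $L=4\Ro-2$, and we may take
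\[
k_A=x^2\big(\tfrac12g_0+\tfrac12p_0-\nu^{-1}p_1\big).
\]
This is trace-free, and $\beta k_A=0$ by \eqref{eq:divH}. So \eqref{eq:S2} gives $\cS_2(k_A)=-n^2x^4/8$. Likewise $\cS_2(k_B)=-n^2y^4/8$.

By \eqref{eq:mixed}, the bilinear part of $\Sigma$ is $h_V+\nu\Hess\varphi$. Hence $k_{AB}=\frac12h_V+\frac\nu2\Hess\varphi$. Since $\beta(\Hess\varphi)=-\nabla\varphi$, equation \eqref{eq:divH} gives $\dv h_V=\frac\nu2\nabla\varphi$. Therefore
\[
\cS_2(k_{AB})=\cS_2(\tfrac12h_V)=-\tfrac18\|h_V\|^2+\tfrac18\|\dv h_V\|^2=-\tfrac18\nu^2\omega+\tfrac18\nu^2\omega=0 .
\]
The three terms lie in different isotypic components, so there are no cross terms.
\end{proof}

\begin{lemma}\label{lem:S4}
$\cS_4(h)=-\frac14\nu\omega$.
\end{lemma}

\begin{proof}
At a point, choose a frame in which $h$ is diagonal with eigenvalues $\lambda_i$, and put $\theta_{ijk}=\nabla_ih_{jk}$. Let $g=e^{sh}$. In the $g$-orthonormal frame $e^{-s\lambda_i/2}e_i$, the components of $\nabla g$ are
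\[
\tilde\theta_{ijk}=s\,\theta_{ijk}\,e^{-s\lambda_i/2}\big(1+\tfrac{s^2}{24}(\lambda_j-\lambda_k)^2+O(s^4)\big)\qquad\text{(no summation)}.
\]
The metrics $g$ and $g_0$ have the same volume form. Integration by parts then gives
\[
\int\operatorname{scal}_g=\int\big(\tr\gamma+\gamma^{ij}\Gamma^k_{il}\Gamma^l_{jk}\big)=\int\Big(\tr\gamma-\tfrac14\sum\tilde\theta_{ijk}^2+\tfrac12\sum\tilde\theta_{ijk}\tilde\theta_{jik}\Big).
\]
Let $m_1,m_2,m_3,m_4$ be the integrals of the sum $\sum\theta_{ijk}^2$ with the weights $\lambda_i^2$, $\lambda_j^2$, $\lambda_i\lambda_j$, $\lambda_j\lambda_k$ respectively. By \eqref{eq:killing}, $2\theta_{ijk}\theta_{jik}=\theta_{kij}^2-\theta_{ijk}^2-\theta_{jik}^2$ for each triple. Taking the coefficient of $s^4$, we find
\[
\cS_4(h)=\tfrac1{24}\|h^2\|^2-\tfrac3{16}m_1-\tfrac1{12}m_2-\tfrac18m_3+\tfrac7{48}m_4 .
\]
Here $m_1=(h^2,M_1)$ and $m_2=(h^2,M_2)$. The identities $\int h_{ab}\nabla_a\nabla_b\tr h^3=0$ and $\int\Delta\tr h^4=0$ give $m_3=\frac12(h^2,M_3)$ and $m_4=\|h^2\|^2-2m_2$. Hence
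\begin{equation}\label{eq:S4}
16\,\cS_4(h)=\big(h^2,\ 3h^2-3M_1-6M_2-M_3\big).
\end{equation}

The $x^4$ term of \eqref{eq:S4} is $x^4\langle p_1,-6\nu p_2\rangle=0$, and similarly for $y^4$. The $x^3y$ and $xy^3$ terms vanish by orthogonality of isotypic components.

There are two contributions to the $x^2y^2$ term. The $L^2$ product of a left-invariant and a right-invariant symmetric tensor is the product of their traces divided by $N$. The $x^2$ parts of $h^2$, $M_1$ and $M_2$ have trace $\nu|A|^2$, and $M_3$ is trace-free. So pairing $x^2$ parts with $y^2$ parts contributes $2(3-3-6)\nu^2\omega=-12\nu^2\omega$. By \eqref{eq:mixed}, the bilinear parts contribute
\begin{equation}\label{eq:bil}
12\|H\|^2-3\nu(H,\Hess\varphi)+24(H,\Ro H)-2(H,h_V).
\end{equation}
Polarising \eqref{eq:hX} gives $\sum_bh_{e_b}h_Ah_{e_b}=\mu h_A$. With \eqref{eq:divH} and \eqref{eq:schur} we obtain
\[
\|H\|^2=\tfrac12(\nu^2+\mu\nu)\omega,\qquad(H,\Hess\varphi)=\nu\omega,\qquad(H,h_V)=\mu\|V\|^2=\mu\nu\omega .
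\]
The operator $\Ro=1-q/2$ commutes with the equivariant map $A\otimes B\mapsto H$. So \eqref{eq:schur} gives
\[
(H,\Ro H)=\frac{\nu^2\omega}{2N}f_{aa'l}f_{bb'l}\big(\tr(D_aD_bD_{b'}D_{a'})+\tr(D_aD_bD_{a'}D_{b'})\big)=\frac{\nu^2\omega}8 .
\]
For the last step, note that $f_{bb'l}D_bD_{b'}=\frac12J_l$ by \eqref{eq:tri}, and that the second trace is symmetric in $a,a'$.

Thus \eqref{eq:bil} equals $(6\nu^2+4\mu\nu)\omega$. Altogether $16\cS_4(h)=(4\mu-6\nu)\nu\omega=-4\nu\omega$.
\end{proof}

Substituting Lemmas \ref{lem:S2} and \ref{lem:S4} into Lemma \ref{lem:action} completes the proof of Proposition \ref{prop:coeff}.

\subsection{A uniform lower bound for $\Phi$}
\begin{proposition}\label{prop:loj}
For small $|\eta|$ we have $|\Phi(\eta)|\geq\rho^3$. Consequently
\[
\rho^3+\|P(g_\eta)\|_{H^1}\leq C\|\Pi P(g_\eta)\| .
\]
\end{proposition}

\begin{proof}
The second inequality follows from the first and Lemma \ref{lem:approx}. For the first, we may assume $\rho=\|A\|_\op>0$. Suppose that $\|\Phi_1(\eta)\|_\op\leq\rho^3$.

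Let $r=\tau(A^2)^{1/2}$. By \eqref{eq:Phi}, each eigenvalue $\alpha$ of $A$ satisfies $|\alpha^2-r^2|\leq C\rho^3$. Hence $r=\rho+O(\rho^2)$ and
\[
A=r\Lambda'+A',\qquad\Lambda'=\operatorname{sign}A,\qquad\Lambda'^2=1,\qquad\|A'\|_\op\leq C\rho^2 .
\]
Since $\tr A=0$ and $|A|=nr/\sqrt2$, we get
\[
|\tr\Lambda'|\leq Cnr\leq C|\eta|<1 .
\]
The left side is an integer, so $\tr\Lambda'=0$. This is already a contradiction if $n$ is odd.

If $n$ is even, it gives $\tau(A')=0$. Therefore
\[
\tau\big(\Lambda'(A^2)_0\big)=2r\,\tau(A')+\tau(\Lambda'A'^2)=O(\rho^4).
\]
By Proposition \ref{prop:coeff} and the bound $\tau(B^2)\leq\rho^2$,
\[
\tau(\Lambda'\Phi_1)=\frac2\nu\rho^3-\frac{n^2}{2N}\tau(B^2)\rho+O(\rho^4)\geq\Big(2-\frac8{15}-C\rho\Big)\rho^3>\rho^3 .
\]
This is again a contradiction. Thus $|\Phi(\eta)|\geq\|\Phi_1(\eta)\|_\op>\rho^3$.
\end{proof}

\section{Rigidity via the Ricci--DeTurck flow}\label{sec:flow}
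\subsection{Einstein metrics near $g_0$}
For a metric $g$ near $g_0$, define $\eta=\eta(g)$ by $h_\eta=\Pi(g-g_0)$, and put
\[
e(g)=\|g-g_{\eta}\|_{H^2}.
\]
The tensor $k=g-g_\eta$ is orthogonal to $\varepsilon$. By Lemma \ref{lem:spec} it decomposes as
\begin{equation}\label{eq:k}
k=cg_0+(ug_0+\Hess v)+k_-,
\end{equation}
with $c\in\mathbb R$, $u,v\in\cF$, and $k_-$ in the subspace on which $L\leq-\frac12$. The next lemma needs no gauge condition.

\begin{lemma}\label{lem:static}
Suppose that $\Ric(g)=g$ and $\|g-g_0\|_{C^2}\leq\delta$, with $\delta$ small. Then, with $e=e(g)$ and $w=w(g)$,
\begin{gather*}
\rho^3+\|P(g_\eta)\|_{H^1}\leq C\delta e,\qquad\|Lk-\Lie_wg_0\|\leq C\delta e,\\
\|cg_0\|\leq C\delta e,\qquad\|ug_0\|\leq Ce/n,\qquad\|\Hess v\|\leq Ce .
\end{gather*}
\end{lemma}

\begin{proof}
We have $|\eta|\leq C\delta$, so Section \ref{sec:calcs} applies. Put $p=\|P(g_\eta)\|_{H^1}$. The Einstein equation says that $P(g)_{ij}=(\Lie_wg_0)_{ij}-2\Gamma_{ij}^lw_l$. With \eqref{eq:diff}, this gives
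\begin{equation}\label{eq:static}
\|P(g_\eta)+Lk-\Lie_wg_0\|\leq C\delta(e+\|w\|).
\end{equation}
Both $w(g_\eta)$ and $\beta k$ are orthogonal to the Killing fields. By \eqref{eq:diff}, the Killing part of $w$ therefore has norm at most $C\delta e$. Lemma \ref{lem:korn} and \eqref{eq:static} now give $\|w\|\leq C(p+e)$.

Apply $\Pi$ in \eqref{eq:static}. It annihilates $Lk$ and $\Lie_wg_0$, so $\|\Pi P(g_\eta)\|\leq C\delta(p+e)$. Proposition \ref{prop:loj} yields the first inequality, and hence $\|w\|\leq Ce$. The second inequality then follows from \eqref{eq:static}. Projecting it onto $\mathbb Rg_0$ gives the third.

By \eqref{eq:F}, $\|\nabla v\|\leq C\|\Hess_0v\|\leq Ce$, and so $\|\Hess v\|\leq Ce$. Up to an error of norm $C\delta e$, the component of $w$ in $\nabla\cF$ is $(1-\frac N2)\nabla u+n^{-2}\nabla v$. Hence $\|\nabla u\|\leq Ce/N$ and $\|ug_0\|=\sqrt N\|u\|\leq Ce/n$.
\end{proof}

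\subsection{Controlling the metric by its curvature}
Let $\pi$ be the projection onto $\cV$. A symmetric tensor decomposes pointwise as $h=ug_0+D_a+\pi h$, for a function $u$ and a vector field $a$. Define
\[
\mathcal X(h)=\tfrac12\dv D_a,\qquad\cT h=e^{TL}h+\Lie_{\mathcal X(e^{TL}h)}g_0 .
\]
The second term damps the gauge directions that $e^{TL}$ fails to damp. Indeed, for $v\in\cF$ we have $\pi\Hess v=0$ by Frobenius reciprocity, and then \eqref{eq:F} gives
\begin{equation}\label{eq:THess}
\cT\Hess v=4n^{-2}e^{2T/n^2}\Hess v .
\end{equation}

Let $R^g$ denote the curvature tensor of $g$ in a $g$-orthonormal frame, and put
\[
\vartheta(g)=\sup_G\Big(\sum_{i,j,k,l}\big(R^g_{ijab}R^g_{abkl}-R^g_{ijkl}\big)^2\Big)^{1/2}.
\]
This number depends only on the isometry class of $g$, and $\vartheta(g_0)=0$. For a $2$-tensor $M$, define $(\curl M)_{pj}=f_{klp}\nabla_kM_{jl}$, so that $|\curl M|\leq|\nabla M|$. Set
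\[
K(h)=-2\curl\curl h-\Ro h .
\]

\begin{lemma}\label{lem:inv}
The tensor $K(h)$ is symmetric. If $g=g_0+h$ and $\|h\|_{C^2}\leq\delta\leq\frac12$, then
\[
\vartheta(g)\leq C\delta,\qquad\|K(h)\|_{C^0}\leq\vartheta(g)+C\delta^2 .
\]
\end{lemma}

\begin{proof}
As $(1,3)$-tensors, the curvatures of $g$ and $g_0$ differ by $\nabla_i\Gamma^k_{jl}-\nabla_j\Gamma^k_{il}+\Gamma^k_{ip}\Gamma^p_{jl}-\Gamma^k_{jp}\Gamma^p_{il}$. This expression contains no traces. Since $R_{iabc}R_{jabc}=\delta_{ij}$, applying a matrix $M$ to one index of $R$ gives a tensor of norm $|M|$. In the frame $g^{-1/2}e_i$ we therefore have $|R^g-R-\dot R|\leq C\delta^2$ and $|\dot R|\leq C\delta$, where
\begin{align*}
\dot R_{ijkl}={}&-\tfrac12\big(\nabla_i\nabla_kh_{jl}+\nabla_j\nabla_lh_{ik}-\nabla_i\nabla_lh_{jk}-\nabla_j\nabla_kh_{il}\big)\\
&-\tfrac12\big(h_{ip}R_{pjkl}+h_{jp}R_{ipkl}\big).
\end{align*}
Contracting gives $f_{ijm}f_{klp}\dot R_{ijkl}=K(h)_{mp}$. This is symmetric because $\dot R$ is an algebraic curvature tensor.

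As an operator on $2$-forms, $R$ is the orthogonal projection onto the span of the $J_m$. Up to an error of norm $C\delta^2$,
\[
(R^g)^2-R^g=R\dot R+\dot RR-\dot R .
\]
The right side has norm at most $C\delta$, and its compression to that span is $K(h)$.
\end{proof}

\begin{proposition}\label{prop:sup}
For $n\geq64$, $T\geq2$ and every symmetric $2$-tensor $h$,
\[
\|\cT h\|_{C^2}\leq C_T\|K(h)\|_{C^0}+\big(Ce^{-T/32}+C_T/n\big)\|h\|_{C^2}.
\]
\end{proposition}

\begin{proof}
For a vector field $X$, define vector fields $FX$ and $SX$ by the orthogonal decomposition of the matrix $(\nabla_iX_j)$:
\[
\nabla X=J_{FX}+D_{SX}+\tfrac1N(\dv X)g_0+\pi\nabla X .
\]
Thus $|FX|,|SX|\leq|\nabla X|$, and $SX=\dv D_X$. From the definition of $\curl$,
\[
\curl J_X=-\Ro(\nabla X),\qquad\curl D_X=J_l(\nabla X)D_l,\qquad\curl(ug_0)=-J_{\nabla u}.
\]
The map $M\mapsto J_lMD_l$ has norm at most $1$, by the Cauchy--Schwarz inequality. Also $|J_{\nabla u}|=N^{-1/2}|\nabla(ug_0)|$.

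Let $h=ug_0+D_a+\pi h$. We write $\equiv$ for equality modulo terms of the following two kinds:
\begin{enumerate}[(a)]
\item a parallel bundle map of norm at most $C$, applied to $\nabla^j\xi$, where $j\leq2$ and $\xi$ is one of $\pi h$, $\pi\nabla a$, $\pi\nabla Fa$, $\pi\nabla Sa$;
\item a parallel bundle map of norm at most $C/n$, applied to $\nabla^2h$.
\end{enumerate}
For $X\in\{a,Fa,Sa\}$, the identities \eqref{eq:tri} give
\[
\curl J_X\equiv-\tfrac12J_{FX}-\tfrac12D_{SX}-\tfrac1N(\dv X)g_0,\qquad\curl D_X\equiv\tfrac12D_{FX}-\tfrac12J_{SX},
\]
with errors that depend only on $\pi\nabla X$. The Ricci identity \eqref{eq:ricci} implies $\curl((\nabla a)^\top)=\frac12J_a$. Expanding the left side and taking its component along the $J_m$, we obtain
\[
F^2a-S^2a\equiv a .
\]
Now apply $\curl$ twice to $h$ and take the symmetric part. The result is
\[
-K(h)\equiv\tfrac12D_{F^2a+S^2a+a}+\big(u+\tfrac1N\dv Sa\big)g_0\equiv D_{a+S^2a}+\big(u+\tfrac1N\dv Sa\big)g_0 .
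\]
Since $\mathcal X(h)=\frac12Sa$, the tensor $\Lie_{\mathcal X(h)}g_0$ is the symmetric part of $\nabla Sa$. We conclude that
\[
h+\Lie_{\mathcal X(h)}g_0\equiv-K(h).
\]

Apply $e^{TL}$, which commutes with all the operators involved. By \eqref{eq:heat}, $\|e^{TL}K(h)\|_{C^2}\leq C_T\|K(h)\|_{C^0}$, and the terms (b) contribute at most $C_T\|h\|_{C^2}/n$. In (a), each $\xi$ is a section of $\cV$ with $\|\xi\|_{C^0}\leq C\|h\|_{C^2}$. Lemma \ref{lem:decay} bounds these terms.
\end{proof}

\subsection{The iteration}
\begin{proposition}\label{prop:step}
There are absolute constants $\delta>0$ and $n_0$ such that the following holds for $n\geq n_0$. Suppose
\[
\Ric(g)=g,\qquad\|g-g_0\|_{C^2}\leq\delta,\qquad\vartheta(g)\leq\delta^2 .
\]
Then $g$ is isometric to a metric $g'$ with $\|g'-g_0\|_{C^2}\leq\delta$ and $e(g')\leq\frac12e(g)$.
\end{proposition}

\begin{proof}
We choose $T\geq2$ large, then $\delta$ small and $n_0$ large in terms of $T$. Let $\eta=\eta(g)$, $e=e(g)$, $h_0=g-g_0$ and $k_0=g-g_\eta$. Fix a smooth function $\chi$ supported in $[1,2]$ with integral $1$, and put
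\[
X(t)=\chi(t)\,\mathcal X(e^{tL}k_0).
\]
Then $\|X(t)\|_{C^7}\leq C\delta$ by \eqref{eq:heat}, and $\|X(t)\|_{H^2}\leq Ce$. Solve \eqref{eq:flow} with $g(0)=g$ using Lemma \ref{lem:smooth}, and set $g'=g(T)$. By \eqref{eq:isom}, $g'$ is isometric to $g$. Note that
\begin{equation}\label{eq:duh}
\int_0^Te^{(T-t)L}\Lie_{X(t)}g_0\,dt=\Lie_{\mathcal X(e^{TL}k_0)}g_0 .
\end{equation}

\emph{The $C^2$ bound.} The tensor $h=g(t)-g_0$ satisfies
\[
\partial_th=Lh+\Lie_Xg_0+\mathcal N,\qquad\mathcal N=P(g(t))-Lh+\Lie_Xh .
\]
By \eqref{eq:quad} and Lemma \ref{lem:smooth}, $\|\mathcal N\|_{C^0}\leq C_T\delta^2$ on $[0,1]$ and $\|\mathcal N\|_{C^2}\leq C_T\delta^2$ on $[1,T]$. Also $|h_0-k_0-h_\eta|\leq C\delta^2$ and $\mathcal X(e^{TL}h_\eta)=0$. Duhamel's formula, \eqref{eq:heat} and \eqref{eq:duh} give $\|h(T)-\cT h_0\|_{C^2}\leq C_T\delta^2$. By Lemma \ref{lem:inv} and Proposition \ref{prop:sup},
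\[
\|g'-g_0\|_{C^2}\leq\big(Ce^{-T/32}+C_T\delta+C_T/n\big)\delta\leq\delta .
\]

\emph{The $H^2$ bound.} The tensor $k=g(t)-g_\eta$ satisfies $\partial_tk=Lk+\Lie_Xg_0+\mathcal N'$, where
\[
\mathcal N'=P(g_\eta)+\big(P(g(t))-P(g_\eta)-Lk\big)+\Lie_Xh .
\]
By \eqref{eq:diff} and Lemma \ref{lem:static}, $\|\mathcal N'\|_{H^1}\leq C_T\delta(e+\|k\|_{H^3})$. For any solution of $\partial_t\xi=L\xi+\zeta$, pairing with $(3-L)^2\xi$ gives the energy estimate
\[
\|\xi(T)\|_{H^2}^2+\int_0^T\|\xi\|_{H^3}^2\,dt\leq C_T\Big(\|\xi(0)\|_{H^2}^2+\int_0^T\|\zeta\|_{H^1}^2\,dt\Big).
\]
Applied to $k$, it yields $\int_0^T\|k\|_{H^3}^2\,dt\leq C_Te^2$ for small $\delta$. Applied to the solution with $\xi(0)=0$ and $\zeta=\mathcal N'$, together with \eqref{eq:duh}, it then yields
\[
\|k(T)-\cT k_0\|_{H^2}\leq C_T\delta e .
\]

Decompose $k_0$ as in \eqref{eq:k}. We have $\|\cT k_-\|_{H^2}\leq C\|e^{TL}k_-\|_{H^4}\leq Ce^{-T/2}e(g)$. The other components are controlled by Lemma \ref{lem:static} and \eqref{eq:THess}. Hence
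\[
\|k(T)\|_{H^2}\leq\big(Ce^{-T/2}+C_T\delta+C_T/n\big)\,e(g).
\]
Finally, $\eta'=\eta(g')$ satisfies $h_{\eta'-\eta}=\Pi k(T)$. By Lemma \ref{lem:approx} and polarisation, $\|g_{\eta'}-g_\eta\|_{H^2}\leq C|\eta'-\eta|$. So $e(g')\leq C\|k(T)\|_{H^2}\leq\frac12e(g)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmA}]
Let $\Ric(g)=\lambda g$ and $|g-g_0|\leq\delta_0$. Run \eqref{eq:flow} with $X=0$ up to time $1$. Lemma \ref{lem:smooth} gives $\|g(1)-g_0\|_{C^6}\leq C\delta_0$. By \eqref{eq:isom}, $g(1)$ is isometric to $\sigma g$, where $\sigma=1+(1-\lambda)(e^2-1)$.

Comparing volumes gives $\frac N2|\log\sigma|\leq C\sqrt N\delta_0$. Hence $|\sigma-1|$ and $|\lambda-1|$ are at most $C\delta_0/\sqrt N$. As $|g_0|=\sqrt N$, we may replace $g$ by the homothetic metric $(\lambda/\sigma)g(1)$ and assume that
\[
\Ric(g)=g,\qquad\|g-g_0\|_{C^6}\leq C\delta_0 .
\]

Suppose first that $n\geq n_0$. By Lemma \ref{lem:inv}, the hypotheses of Proposition \ref{prop:step} hold once $\delta_0$ is a small multiple of $\delta^2$. Since $\vartheta$ is an isometry invariant, the proposition can be applied repeatedly. We obtain metrics $g^{(j)}$ isometric to $g$, with $\|g^{(j)}-g_0\|_{C^2}\leq\delta$ and $e(g^{(j)})\to0$.

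Lemma \ref{lem:static} gives $\eta(g^{(j)})\to0$. So $g^{(j)}\to g_0$ in $H^2$, and the convergence is uniform by the Arzel\`a--Ascoli theorem. The compact spaces $(G,g)$ and $(G,g_0)$ are thus at Gromov--Hausdorff distance zero. They are isometric as metric spaces, and hence as Riemannian manifolds by the Myers--Steenrod theorem.

Only finitely many values $n<n_0$ remain, so we may now let constants depend on $n$. Let $\psi_X$ be the map $x\mapsto\exp_xX(x)$. At $g=g_0$, the derivative of $X\mapsto w(\psi_X^*g)$ at $X=0$ is $L$. By Lemma \ref{lem:spec}, $L:C^{3,\alpha}\to C^{1,\alpha}$ is invertible on the orthogonal complement of the Killing fields. By the implicit function theorem, after a diffeomorphism we may assume that $w(g)$ is a Killing field of $g_0$ and $\|g-g_0\|_{C^2}\leq\delta'$, where $\delta'\to0$ as $\delta_0\to0$.

Lemma \ref{lem:static} now gives $\|Lk\|\leq C\delta'\|k\|_{H^2}$. Since $k\perp\ker L$, we have $\|k\|_{H^2}\leq Cn^2\|Lk\|$. So $k=0$ if $\delta_0$ is small enough. The same lemma then gives $\eta=0$, and therefore $g=g_0$.
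\end{proof}

\section{Nearby Einstein metrics and other rigidity problems}\label{sec:sharp}
\subsection{The metrics of D'Atri--Ziller and Jensen}
Let $\mathfrak g=\mathfrak k\oplus\mathfrak m$ be an irreducible symmetric decomposition of a compact simple Lie algebra. Write $\mathfrak k=\bigoplus\mathfrak k_i$, with each ideal simple or one-dimensional. Let $a_i$ be the ratio of the Killing form of $\mathfrak k_i$ to that of $\mathfrak g$. Consider the left-invariant metric equal to $x_ig_0$ on $\mathfrak k_i$ and to $g_0$ on $\mathfrak m$, where $\Ric(g_0)=g_0$. By \cite{DZ}, its Ricci endomorphism has the eigenvalues
\begin{equation}\label{eq:DZ}
\frac{a_i}{x_i}+(1-a_i)x_i\ \text{ on }\mathfrak k_i,\qquad2-\frac2{\dim\mathfrak m}\sum_i(1-a_i)x_i\dim\mathfrak k_i\ \text{ on }\mathfrak m .
\end{equation}

By \cite{OT}, the identity component of the isometry group of a left-invariant metric on a compact simple group consists of products of left and right translations. Comparing dimensions of isometry groups, such a metric is homothetic to $g_0$ only if it is itself bi-invariant.

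\begin{proof}[Proof of Theorem \ref{ThmB}]
If $g_0\leq g\leq(1+b)g_0$, then $|g-g_0|\leq b\sqrt N<bn$. So both lower bounds follow from Theorem \ref{ThmA}.

For the upper bounds write $n=n_1+n_2$ with $n_1-n_2=j$, and take $\mathfrak k=\mathbb R\oplus\mathfrak{su}_{n_1}\oplus\mathfrak{su}_{n_2}$. Then $a_0=0$, $a_1=n_1/n$ and $a_2=n_2/n$. Put
\[
x_1=a_1z,\qquad x_2=a_2z,\qquad x_0=z^{-1}+a_1a_2z .
\]
The three eigenvalues on $\mathfrak k$ in \eqref{eq:DZ} all equal $x_0$. The eigenvalue on $\mathfrak m$ agrees with them precisely when
\[
\Big(1-\frac{n_1n_2+1}{n^2}\Big)z^2-2z+1+\frac1{n_1n_2}=0 .
\]
The coefficients differ by $O(n^{-2})$ from those of $\frac34z^2-2z+1$, which has the simple root $2$. So there is a root $z=2+O(n^{-2})$. It gives an Einstein metric $g\in\mathcal E_n$ with
\[
x_1=1+\frac jn+O(n^{-2}),\qquad x_2=1-\frac jn+O(n^{-2}),\qquad x_0=1+O(n^{-2}).
\]
For this metric $|g-g_0|^2=j^2/2+o(1)$. Also $g_0\leq g/x_2\leq\big(1+2j/n+O(n^{-2})\big)g_0$.

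For $SO_n$ take $\mathfrak k=\mathfrak{so}_{n-1}$, so that $a_1=\frac{n-3}{n-2}$. By \eqref{eq:DZ}, the metric with $x_1=\frac{n-3}{n-1}$ is Einstein (cf.\ \cite{Jen}). It satisfies $|g/x_1-g_0|=2\sqrt{n-1}/(n-3)$.
\end{proof}

\subsection{Other rigidity problems}
It is natural to ask whether the metrics above are asymptotically the nearest ones, so that $nb_n=2j+o(1)$. Our argument does not decide this. It needs $|g-g_0|$ to be small, whereas the question concerns metrics for which $|g-g_0|$ is merely bounded.

One can also ask for the order of the $C^0$ radius of rigidity of $SU_n/SO_n$ and of the complex Grassmannians, in the cases treated in \cite{Hall,HSS,SS1}. Lemma \ref{lem:smooth} holds, with the same proof, on any compact symmetric space with $\Ric=g$. The spectral and algebraic parts of the argument would have to be redone.

\end{document}
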